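# Non-uniqueness just below Lipschitz regularity for one-dimensional conservation laws with a strictly convex entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth, strictly hyperbolic $3\times3$ system with a uniformly convex entropy for which some arbitrarily small data admit two solutions. Both solutions are Hölder continuous with every exponent $\alpha<1$, and both conserve every entropy. The exponent and the number of equations are optimal. We also give an example in which every characteristic field is genuinely nonlinear or linearly degenerate. The proofs do not use convex integration.

## 1. Introduction

Consider a smooth, strictly hyperbolic system
$$u_t+f(u)_x=0,\qquad x\in\mathbb R,\quad u\in\mathbb R^n, \tag{1}$$
with a strictly convex entropy $\eta$ and entropy flux $q$, so that $\nabla q=\nabla\eta\,Df$.

### Known results

Lipschitz solutions are unique among bounded entropy solutions (Dafermos [11], DiPerna [13]). Admissible solutions of small total variation are unique (Bianchini–Bressan [1], Bressan–De Lellis [4], Bressan–Guerra [5]). For genuinely nonlinear $2\times2$ systems, small $C^\alpha$ solutions are unique when $\alpha>1/2$ (Cheng–Faile–Krupa [7]).

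Bressan [3, Open Problem 6] asked for a system with a strictly convex entropy and an $L^\infty$ datum having two entropy solutions. Such examples are known for large discontinuous data.

* Sever [19] found non-unique self-similar solutions of a Riemann problem for a $5\times5$ system.
* Krupa [16] recently constructed infinitely many entropy solutions of a Riemann problem for a $p$-system that is not genuinely nonlinear. These convex integration solutions are only bounded and lack strong traces. In his example, requiring strong traces restores uniqueness.

Chen–Vasseur–Yu [6] constructed non-unique continuous solutions of $2\times2$ systems, but without an entropy inequality.

This left open whether *continuous entropy solutions* of a one-dimensional system can be non-unique. The question is raised for $2\times2$ systems in [6] and [7]. Krupa [16] asks more generally for a system with uniqueness for some data and non-uniqueness for others, among solutions of equal regularity.

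### New results

**Theorem 1.** There is a uniformly strictly hyperbolic flux $f\in C^\infty(\mathbb R^3;\mathbb R^3)$, with a smooth uniformly convex entropy, that has the following property. For every $\varepsilon>0$ and $\alpha_0<1$ there are two weak solutions $u,\bar u$ of (1) on $[0,\infty)\times\mathbb R$ such that:

1. They have the same initial datum, which is compactly supported and smooth for $x\ne0$, but $u(t)\neq\bar u(t)$ for every $t>0$.
2. They belong to $C^\alpha_{t,x}$ for every $\alpha<1$, and their $C^{\alpha_0}$ norms are at most $\varepsilon$.
3. Each is the limit, in every $C^\alpha$ with $\alpha<1$, of $C^\infty$ solutions. In particular, both satisfy the entropy equality for every entropy pair.

For any $m$, the flux can be chosen arbitrarily $C^m$-close to the linear flux $(-u_1,0,u_3)$.

**Theorem 2.** There is a smooth, strictly hyperbolic $7\times7$ system on a ball about the origin, with a uniformly convex entropy, three linearly degenerate fields and four genuinely nonlinear fields, for which conclusions 1–3 hold on $[0,T]\times\mathbb R$ for any given $T<\infty$, $\varepsilon>0$ and $\alpha_0<1$.

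The solutions are continuous, so they have strong traces and satisfy every shock admissibility condition. Moreover, by weak–strong uniqueness, any selection of entropy solutions must select the smooth solutions in conclusion 3. Hence no selection is continuous on a $C^\alpha$-neighbourhood of the zero datum, even as a map into distributions. This limits the extensions of the $BV$ semigroup sought in [3, Open Problem 5].

The exponent $\alpha=1$ is excluded by [11, 13]. Two equations are excluded by the following complement to [7], which needs neither smallness nor genuine nonlinearity.

**Proposition 3.** Let $n=2$ and $\alpha>1/2$. Two weak solutions in $C^\alpha([0,T]\times\mathbb R)$ with the same initial datum, and with values in a compact subset of the domain of strict hyperbolicity, coincide.

Our systems are constructed for the purpose. We make no claim about physical systems, or about $n=2$ with $\alpha\le1/2$.

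### The idea

We start from an observation of Bourdarias, Gisclon and Junca [2] in gas chromatography. A linearly degenerate field can carry an arbitrary profile that enters the remaining equations only as a coefficient depending on one variable. Estimates then need no derivative of the profile, and its fast oscillations act only through averages. They used this to prove stability.

We use it to build an amplifier. A tiny *signal* carried by such a field scatters a stationary oscillating *pump* into the third family, and the output is larger than the signal. The output is the signal for the next amplifier, in which the outer families exchange roles. From time to time the coupling is quadratic in the signal, and averaging then lowers the frequency. Infinitely many amplifiers accumulate at $(t,x)=(0,0)$. In one solution all signals vanish, and in the other none does.

Resonant scattering by a contact field goes back to Majda–Rosales [18]. Amplification of variation in $3\times3$ systems was studied by Joly–Métivier–Rauch [14] and Young [20]. Cascades from infinite frequency produce non-uniqueness for other equations in [8, 9, 12].

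## 2. A class of systems with an entropy

Put $s=t+x$ and $y=t-x$. Let $K,L$ be smooth functions of $z=(a,p,b)$ that are *separated*: at each point, all derivatives of at least one of them vanish. Consider
$$a_y+(L_a)_s=0,\qquad p_s+p_y+(K_p)_y+(L_p)_s=0,\qquad b_s+(K_b)_y=0. \tag{2}$$
This is $S_s+Y_y=0$ with $S=(L_a,\,p+L_p,\,b)$ and $Y=(a,\,p+K_p,\,K_b)$. It has the form (1) with
$$u=S+Y,\qquad f=S-Y .$$

Define
$$E_S=\tfrac12(p^2+b^2)+aL_a+pL_p-L,\qquad E_Y=\tfrac12(a^2+p^2)+pK_p+bK_b-K,$$
and $\zeta=(a-K_a,\,p,\,b-L_b)$. Separation gives $K_a\,dL_a=L_b\,dK_b=0$, and therefore
$$dE_S=\zeta\cdot dS,\qquad dE_Y=\zeta\cdot dY. \tag{3}$$
So $\eta=E_S+E_Y$, $q=E_S-E_Y$ is an entropy pair.

We call the case $K=L=0$ the *free system*. There $u=(a,2p,b)$, $f=(-u_1,0,u_3)$ and $\eta=\frac12u_1^2+\frac14u_2^2+\frac12u_3^2$. If $K,L$ are supported in the unit ball and small in $C^3$, then $z\mapsto u$ is a diffeomorphism of $\mathbb R^3$, $f$ is uniformly strictly hyperbolic, and $\eta$ is uniformly convex.

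System (2) is symmetric under $(s,a,K)\leftrightarrow(y,b,L)$. Where $L=0$ we have $a=a(s)$, and $(p,b)$ solves an evolution equation in $s$ with $a(s)$ as a coefficient. This is the structure found in [2].

## 3. The amplifier

We write $\hat h(\xi)=\int h(y)e^{-i\xi y}dy$, and $C$ denotes absolute constants. Fix three real functions:

* $\chi\in C_c^\infty(-6,6)$, with $0\le\chi\le1$ and $\chi=1$ on $[-5,5]$;
* $\psi\in C_c^\infty(\frac12,\frac32)$, with $0\le\psi\le1$ and $\psi=1$ on $[\frac34,\frac54]$;
* $\beta\in C_c^\infty(-1,1)$, with $\hat\beta\ge0$ and $\hat\beta(0)=1$.

Let $A(\theta)$ be the orthogonal projection of $\mathbb R^2$ onto the line spanned by $(\cos\theta,\sin\theta)$. Then
$$A(0)=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad A'(0)=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \|A'\|=1,\qquad\|A''\|=2 .$$

Throughout this section $0<w\le1$, $\tau=w/8$, $\omega\ge1/w$ and $\Lambda\ge1$. The pump profile is
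$$P(y)=\frac\Lambda\omega\,\beta(y/w)\cos\omega y .$$
The *input* $g(s)$ is continuous and $\theta_0(s)$ is smooth. Both are real and supported in $(-\tau,\tau)$. We assume that $\int|\theta_0'|\le\frac12$, and that $\theta_0$ vanishes on an interval containing $0$ and $\operatorname{supp}g$.

We shall produce an *output* $\sigma(y)$ with the following properties, where $C_0\ge1$ is absolute.

**(T1)** $\sigma$ is smooth and supported in $[-8w,8w]$. It depends continuously on $(g,\Lambda)$ in the supremum norms, and it vanishes if $g=0$.

**(T2)** $\|\sigma\|_\infty+\omega^{-1}\|\sigma'\|_\infty\le C_0\Lambda\|g\|_1$.

**(T3)** $\displaystyle|\hat\sigma(\omega)|\ge\frac{\Lambda w}4\Big(|\hat g(\omega)|-C_0\|g\|_1\big(\omega\|g\|_1+\|g\|_\infty+\Lambda^{-1}\big)\Big)$.

No derivative of $g$ appears in these estimates.

**Lemma 4.** Consider
$$Z_s+A(\theta_0(s)+g(s))Z_y=0. \tag{4}$$
Let $Z^0$ be the solution for $g=0$ with $Z^0(\tau)=(P,0)$. Let $Z^g$ be the solution that equals $Z^0$ for $s\le-\tau$. Then $Z^g(s)$ is supported in $[-2w,2w]$ for $|s|\le\tau$, and
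$$|Z^g|\le C\Lambda/\omega,\qquad|\nabla Z^g|\le C\Lambda\qquad\text{on }\mathbb R^2.$$
The second component $\sigma=Z^g_2(\tau,\cdot)$ satisfies (T1)–(T3).

*Proof.* The matrix $A$ is symmetric with eigenvalues $0$ and $1$. This gives the support statement and the identity $|\hat Z^g(s,\xi)|=|\hat P(\xi)|$. Since $\omega w\ge1$ and $\hat\beta\ge0$,
$$\int|\xi|^m|\hat P|\,d\xi\le C_m\Lambda\omega^{m-1},\qquad \hat P(\omega)\ge\frac{\Lambda w}{2\omega}. \tag{5}$$
The bounds on $Z^g$ and $Z^g_y$ follow, and (4) then bounds $Z^g_s$. Property (T1) follows from (5) and dominated convergence.

Fix $\xi$. Let $U(s)$ solve $U'=-i\xi A(\theta_0)U$ with $U(0)=I$, and put $E=U(\tau)$. Then
$$\hat Z^g(s)=U(s)Q(s)E^*(\hat P,0)^T,$$
where $Q$ is the unitary solution of
$$Q'=-i\xi\,U^*\big(A(g)-A(0)\big)U\,Q,\qquad Q(-\tau)=I.$$
In particular,
$$\hat\sigma=\big(E(Q(\tau)-I)E^*\big)_{21}\hat P,\qquad\|Q(s)-I\|\le|\xi|\,\|g\|_1 . \tag{6}$$
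Together with (5), this proves (T2).

On $\operatorname{supp}g$ we have $U(s)=\operatorname{diag}(e^{-i\xi s},1)$. Integrating the equation for $Q$ gives
$$\|Q(\tau)-I-X\|\le\xi^2\|g\|_1^2+|\xi|\,\|g\|_\infty\|g\|_1,\qquad X=-i\xi\begin{pmatrix}0&\overline{\hat g(\xi)}\\ \hat g(\xi)&0\end{pmatrix}. \tag{7}$$

Let $\mathcal R(s)$ be the rotation by the angle $\theta_0(s)$. Then
$$(\mathcal R^TU)'=-i\xi A(0)\mathcal R^TU+(\mathcal R^T)'U,\qquad \mathcal R(0)=\mathcal R(\tau)=I.$$
Hence $\|E-e^{-i\xi\tau A(0)}\|\le\int|\theta_0'|$, so $|E_{21}|\le\frac12$. Since $E$ is unitary,
$$|(EXE^*)_{21}|=\big|E_{22}X_{21}\overline{E_{11}}+E_{21}X_{12}\overline{E_{12}}\big|\ge(1-2|E_{21}|^2)\,|\xi\hat g(\xi)|\ge\tfrac12|\xi\hat g(\xi)|.$$
Combining this with (5)–(7) at $\xi=\omega$ proves (T3). ∎

For Theorem 1 we need a coupling that vanishes near the coordinate planes. We therefore place the waves on plateaus of height $w$. For $W=(p,b)$ and $Z=W-(w,w)$, set
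$$M_w(W,\theta)=\tfrac12\,\psi(p/w)\,\psi(b/w)\;Z\cdot\big(A(\theta)-A(0)\big)Z,$$
and consider
$$W_s+\big(A(0)W+\nabla_WM_w(W,\theta(s))\big)_y=0,\qquad\theta=\theta_0+g. \tag{8}$$

**Lemma 5.** There is an absolute $c_0>0$ with the following property. If $\|\theta_0\|_\infty+\|g\|_\infty\le c_0$ and $\Lambda\le c_0\omega w$, then (8) has a solution $W^g=(p,b)$ on $\mathbb R^2$, smooth if $g$ is smooth, such that:

(a) $W^g=W^0$ for $s\le-\tau$. Outside the rectangle $\{|s|\le\tau,\ |y|\le8w\}$, the free equations $p_s+p_y=b_s=0$ hold.

(b) $p$ is supported in $\{|y-s|\le9w\}$, and $b$ in $\{|y|\le12w\}$. Everywhere $|p|\le2w$. If $|s|\le\tau$ and $p\neq0$, then $|b-w|\le w/4$.

(c) $\|W^g\|_{C^\alpha(\mathbb R^2)}\le C(w^{1-\alpha}+\Lambda\omega^{\alpha-1})$.

(d) For $s\ge\tau$ we have $b=w\chi(y/2w)+\sigma(y)$, where $\sigma$ satisfies (T1)–(T3).

*Proof.* We first construct the solution without the oscillating pump. Let
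$$V^*=\big(w\chi((y-s)/w),\ w\chi(y/2w)\big),$$
which solves (8) with $\theta=0$. Let $V^0$ solve (8) with $\theta=\theta_0$ and $V^0(\tau)=V^*(\tau)$. Let $V^g$ solve (8) with $\theta=\theta_0+g$ and $V^g(-\tau)=V^0(-\tau)$.

To justify this, rescale $s,y,W$ by $w$, which reduces matters to $w=1$. We use the standard $H^m$ theory of quasilinear symmetric hyperbolic systems [15, 17]. The symmetrizer is the identity, and $M_1$ and its $W$-derivatives are $O(|\theta|)$. So solutions $V,\tilde V$ in a bounded subset of $H^3$, with coefficients $\theta,\tilde\theta$, satisfy
$$\Big|\frac d{ds}\|V\|_{H^m}\Big|\le C_m|\theta|\,\|V\|_{H^m}\quad(m\ge3),$$
$$\Big|\frac d{ds}\|V-\tilde V\|_{H^2}\Big|\le C\big(\|V-\tilde V\|_{H^2}+|\theta-\tilde\theta|\big).$$
Only $y$-derivatives are taken, so continuity of $\theta$ is enough. For small $c_0$, the solutions therefore exist for all $s$ and are smooth in $y$. Undoing the scaling gives
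$$|V^g-V^*|\le Cc_0w,\qquad|\nabla V^g|\le C,\qquad |V^g-V^{\tilde g}|+w|\partial_y(V^g-V^{\tilde g})|\le C\|g-\tilde g\|_1. \tag{9}$$

Let $|s|\le\tau$. Outside $\{\frac{39}8w\le|y|\le\frac{49}8w\}$, either $V^*$ is the constant $(w,w)$ or its first component vanishes. There $V^*$ solves (8) for every $\theta$. The propagation speeds are at most $2$ in absolute value, so each of the two evolutions enlarges this set by at most $w/2$. Thus
$$V^g=(w,w)\ \text{ for }|y|\le3w,\qquad V^g=V^*\ \text{ for }|y|\ge8w. \tag{10}$$

Now set $W^g=V^g+Z^g$, with $Z^g$ from Lemma 4. For small $c_0$ we have $|V^g-V^*|+|Z^g|\le w/4$. Hence $W^g$ is an exact solution of (8):

* for $|s|\le\tau$ and $|y|<3w$, the cutoffs $\psi$ equal $1$ and (8) reduces to (4);
* for $|s|\le\tau$ and $|y|>2w$, we have $Z^g=0$;
* for $|s|\ge\tau$, equation (8) is linear.

Statements (a)–(c) follow from (9), (10), Lemma 4 and interpolation.

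Finally, $\sigma=Z_2^g(\tau)+(V^g-V^0)_2(\tau)$. The second term is supported in $[-8w,8w]$. By (9), it adds at most $C\|g\|_1$ to the left side of (T2), and it changes $\hat\sigma(\omega)$ by at most $Cw\|g\|_1$. This proves (d) after enlarging $C_0$. ∎

## 4. An infinite chain of nonzero signals

Put $C_1=\max(128C_0,\,2\|\beta\|_\infty)$ and
$$\rho_j=2^{-((j-1)!)^2},\qquad N_j=4j^4+9j^3+j^2-j .$$
Thus $\rho_{j+1}=\rho_j^{j^2}$. Let $j_0$ be large. Enumerate the pairs $(j,i)$ with $j\ge j_0$ and $0\le i\le N_j$ in lexicographic order as $k=1,2,\dots$. Larger $k$ will mean earlier time. For $k\leftrightarrow(j,i)$, define
$$w_k=100^{-i}\rho_j,\qquad \omega_k=\frac1{8\rho_{j+1}},\qquad \delta_k=\rho_j^{2j^2+i},\qquad R_k=C_1^{N_j-i+1},$$
$$\kappa_k=w_{k+1}^{\,j},\qquad I_k=[\rho_j^{-2},\rho_j^{-3j}],\qquad d_k=\begin{cases}1,&i<N_j,\\2,&i=N_j.\end{cases}$$

Since $N_j$ is a polynomial in $j$, for large $j_0$ we have
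$$\rho_j^2\le w_k\le\rho_j,\qquad w_{k+1}\le\frac{w_k}{100},\qquad R_k,R_{k+1}\le\rho_j^{-1},\qquad\delta_k\le\frac{w_k}4,\qquad\omega_k\delta_k\le\rho_j^2. \tag{11}$$
Also, for every $\alpha<1$ and every choice of $\Lambda_k\in I_k$,
$$\sum_k\big(w_k^{1-\alpha}+\Lambda_k\omega_k^{\alpha-1}\big)\le\sum_j(N_j+1)\big(\rho_j^{1-\alpha}+8\rho_j^{(1-\alpha)j^2-3j}\big)<\infty. \tag{12}$$

Let $\mathcal S_k$ be the set of real $1$-Lipschitz functions $\sigma$ supported in $[-8w_k,8w_k]$ with
$$\|\sigma\|_\infty\le\delta_k,\qquad|\hat\sigma(\omega_k)|\ge w_k\delta_k/R_k .$$
This set is compact in the supremum norm and does not contain $0$. It is nonempty, because it contains $\delta_k\beta(y/w_k)\cos(\omega_ky)/\|\beta\|_\infty$.

For $\sigma\in\mathcal S_{k+1}\cup\{0\}$ and $\Lambda\in I_k$, let $\mathcal T_k(\sigma,\Lambda)$ be the output of an amplifier with parameters $w_k,\omega_k,\Lambda$ and input
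$$g=\kappa_k(\sigma/w_{k+1})^{d_k}. \tag{13}$$
For Theorem 2 we use Lemma 4 with $\theta_0=0$. For Theorem 1 we use Lemma 5 with
$$\theta_0(s)=\phi_k\big(w_{k+1}\chi(s/2w_{k+1})\big),\qquad \phi_k(r)=\kappa_k\,\psi(r/w_{k+1})\,(r/w_{k+1}-1)^{d_k}.$$
This $\theta_0$ is supported in $\{10w_{k+1}\le|s|\le12w_{k+1}\}$, and $\int|\theta_0'|\le C\kappa_k$. Also $12w_{k+1}<w_k/8$ and $\omega_kw_k\ge\rho_j^{2-j^2}/8$. So the hypotheses of both lemmas hold for large $j_0$. Note that
$$\phi_k\big(w_{k+1}\chi(s/2w_{k+1})+\sigma(s)\big)=\theta_0(s)+g(s). \tag{14}$$

**Lemma 6.** If $j_0$ is large, then for either type of amplifier there are $\Lambda_k\in I_k$ and smooth $\sigma_k\in\mathcal S_k$ such that
$$\sigma_k=\mathcal T_k(\sigma_{k+1},\Lambda_k)\qquad\text{for all }k\ge1.$$

*Proof.* We first show that for each $\sigma\in\mathcal S_{k+1}$ there is $\Lambda\in I_k$ with $\mathcal T_k(\sigma,\Lambda)\in\mathcal S_k$. Let $g$ be given by (13), and put
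$$\mu=\kappa_kw_{k+1}(\delta_{k+1}/w_{k+1})^{d_k}.$$
Clearly $\|g\|_1\le16\mu$. We claim that
$$\|g\|_1\ge\frac\mu{16R_{k+1}^2},\qquad\frac{|\hat g(\omega_k)|}{\|g\|_1}\ge\frac{C_1}{16R_k},\qquad\rho_j^{-j}\le\frac{\delta_k}\mu\le\rho_j^{-2j-1}. \tag{15}$$

*Case $d_k=1$.* Here $\omega_k=\omega_{k+1}$ and $R_k=C_1R_{k+1}$. So $\|g\|_1\ge|\hat g(\omega_k)|\ge\mu/R_{k+1}$, which gives the first two claims. The third follows from $\delta_k/\mu=\rho_j^{-1}w_{k+1}^{-j}$ and (11).

*Case $d_k=2$.* The Cauchy–Schwarz inequality gives $\|\sigma\|_2^2\ge|\hat\sigma(\omega_{k+1})|^2/(16w_{k+1})$, which proves the first claim. Since $w_{k+1}=\rho_{j+1}$, we have $|\omega_ks|\le1$ on $\operatorname{supp}g$. As $g\ge0$, this gives $|\hat g(\omega_k)|\ge\frac12\|g\|_1$. The second claim follows because $R_k=C_1$. Finally, by the choice of $N_j$,
$$\mu=\rho_{j+1}^{\,j-1+4(j+1)^2}=\rho_j^{4j^4+9j^3+3j^2}=\rho_j^{\,j}\,\delta_k .$$

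Now take $\Lambda=\delta_k/(C_0\|g\|_1)$. By (11) and (15),
$$\rho_j^{-j}/(16C_0)\le\Lambda\le16\rho_j^{-2j-3},$$
so $\Lambda\in I_k$. By (T2), the output $\tilde\sigma$ satisfies $\|\tilde\sigma\|_\infty\le\delta_k$ and $\|\tilde\sigma'\|_\infty\le\omega_k\delta_k\le1$.

Each of $\omega_k\|g\|_1$, $\|g\|_\infty$ and $\Lambda^{-1}$ is at most $\rho_j^2$, whereas $|\hat g(\omega_k)|\ge\rho_j\|g\|_1/16$. So for large $j_0$, (T3) gives
$$|\hat{\tilde\sigma}(\omega_k)|\ge\frac{\Lambda w_k}8|\hat g(\omega_k)|\ge\frac{C_1}{128C_0}\,\frac{w_k\delta_k}{R_k}\ge\frac{w_k\delta_k}{R_k}.$$
Thus $\tilde\sigma\in\mathcal S_k$.

Starting from any element of $\mathcal S_{m+1}$, we obtain a chain for $1\le k\le m$. The sets $\mathcal S_k\times I_k$ are compact and the maps $\mathcal T_k$ are continuous. A diagonal subsequence as $m\to\infty$ therefore gives an infinite chain. Each $\sigma_k$ is an output, so it is smooth by (T1). ∎

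With the same numbers $\Lambda_k$, the sequence $\bar\sigma_k=0$ is a second chain.

## 5. Placing the amplifiers in space-time

Let $\ell>0$ be a small absolute constant. Since $k\le Cj^5$ and $w_k\le\rho_j$, we can take $j_0$ so large that $w_k\le\ell^{k+3}$ for all $k$. Define local coordinates
$$(s_k,y_k)=\begin{cases}(s-\ell^{k+1},\ y-\ell^k),&k\text{ odd},\\(y-\ell^{k+1},\ s-\ell^k),&k\text{ even}.\end{cases}$$
They satisfy
$$y_{k+1}=s_k,\qquad s_{k+1}=y_k+\ell^k-\ell^{k+2},\qquad 2t=s_k+y_k+\ell^k+\ell^{k+1}. \tag{16}$$

Let $O_k$ be the point $s_k=y_k=0$, and let $B_k$ be the open disc of radius $\ell^{k+2}$ about it. Draw three lines through $O_k$: the line $y_k=0$, the line of speed $0$, and the line of speed $\lambda_*=\sqrt{2+\sqrt3}$. Their closed $10^4w_k$-neighbourhoods are the *signal*, *pump* and *gate strips of generation $k$*. Gate strips are used only for Theorem 2.

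**Lemma 7.** If $\ell$ is small, then:

(i) Distinct parallel strips are disjoint.

(ii) If three strips have a common point, then two of them have the same generation $k$, and the point lies in $B_k$.

(iii) $B_k$ meets only the strips of generation $k$ and the signal strip of generation $k+1$.

*Proof.* We have $O_k=\ell^k(e_k+O(\ell))$, where the nonzero vector $e_k$ depends only on the parity of $k$ and is parallel to the line $s_k=0$. It is transversal to the three strips of generation $k$. Hence:

(∗) Every point of a strip of generation $k$ is at distance between $\ell^k/C$ and $C\ell^k$ from the parallel line through the origin.

This proves (i).

In (ii), the strips are pairwise transversal by (i). Let $k$ be their least generation. If two had generation greater than $k$, the common point would be within $C\ell^{k+1}$ of the origin, contradicting (∗). So two have generation $k$, and the point is within $Cw_k<\ell^{k+2}$ of $O_k$.

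By (∗), $B_k$ misses all strips of generation less than $k$, and all strips of generation greater than $k$ that are transversal to $e_k$. The remaining strips of generation $m>k$ are the signal strips with $m=k+1,k+3,\dots$. They are centred on the lines $s_k=\ell^m-\ell^{k+1}$, which proves (iii). ∎

Take the chain of Lemma 6. Let $(p_k,c_k)$ be the solution that defines $\mathcal T_k(\sigma_{k+1},\Lambda_k)$, evaluated at $(s_k,y_k)$. These functions are smooth. They are supported in the pump strip and the signal strip of generation $k$, respectively. For $s_k\ge w_k/8$ we have $c_k=c_k^{\rm out}(y_k)$, where
$$c_k^{\rm out}=w_k\chi(\cdot/2w_k)+\sigma_k\quad\text{(Theorem 1)},\qquad c_k^{\rm out}=\sigma_k\quad\text{(Theorem 2)}.$$

For $k_0\le k_1$, define a smooth function $z^{k_1}=(a,p,b)$ by
$$p=\sum_{k_0\le k\le k_1}p_k,\qquad a=\sum_{\substack{k_0\le k\le k_1+1\\k\text{ even}}}c_k,\qquad b=\sum_{\substack{k_0\le k\le k_1+1\\k\text{ odd}}}c_k,$$
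where the last term $c_{k_1+1}$ is replaced by the travelling wave $c^{\rm out}_{k_1+1}(y_{k_1+1})$. We call the strips of generations $k_0,\dots,k_1$ and the signal strip of generation $k_1+1$ *occupied*. Lemma 7 and (16) give two facts.

**(F1)** Every point outside $B_{k_0}\cup\dots\cup B_{k_1}$ has a neighbourhood that meets at most two occupied strips and on which $z^{k_1}$ solves the free system.

**(F2)** For odd $k\in[k_0,k_1]$, we have $z^{k_1}=(c^{\rm out}_{k+1}(s_k),\,p_k,\,c_k)$ on $B_k$. For even $k$ the same holds with $a$ and $b$ exchanged.

Define $\bar z^{k_1}$ in the same way from the zero chain, with the same $\Lambda_k$. It satisfies (F1) and (F2) as well. We record three properties of these sequences.

*Convergence.* By Lemmas 4 and 5 and (12), $z^{k_1}\to z$ and $\bar z^{k_1}\to\bar z$ in $C^\alpha(\mathbb R^2)$ for every $\alpha<1$. The norms of the limits tend to zero as $k_0\to\infty$.

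*Same datum.* For $s_k\le-w_k/8$, the pair $(p_k,c_k)$ does not depend on the chain. On the rest of its support $y_k\ge-12w_k$, so $t>0$ by (16). Hence $z=\bar z$ at $t=0$. The strips of generation $k$ meet $\{t=0\}$ within $C\ell^k$ of the origin. So the datum is compactly supported and smooth for $x\ne0$.

*Distinctness.* Fix $t>0$. For large $k$, (16) gives $s_k\ge w_k/8$ on the $k$-th signal strip at time $t$. There one component of $z-\bar z$ equals $\sigma_k(y_k)\not\equiv0$.

It remains to choose systems for which $z^{k_1}$ and $\bar z^{k_1}$ give classical solutions. Their uniform limits are then weak solutions that conserve every entropy.

## 6. Proof of Theorem 1

In (2), take
$$K=\sum_{k\text{ odd}}M_{w_k}\big((p,b),\phi_k(a)\big),\qquad L=\sum_{k\text{ even}}M_{w_k}\big((p,a),\phi_k(b)\big).$$
The term of index $k$ is compactly supported in
$$\{\tfrac12w_k<p<\tfrac32w_k,\quad 0<a<\tfrac32w_k,\quad 0<b<\tfrac32w_k\}, \tag{17}$$
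and these sets are disjoint. Its $C^m$ norm is at most $C_m\kappa_kw_{k+1}^{-m}=C_mw_{k+1}^{\,j-m}$. Thus the series converge in every $C^m$, and $K,L$ are smooth and separated. For each fixed $m$, their $C^m$ norms tend to zero as $j_0\to\infty$. Section 2 now gives a flux and an entropy with the stated properties.

We check that $z^{k_1}$ solves (2). All derivatives of $K$ and $L$ vanish where $apb=0$. By (F1), the equations therefore hold outside the discs.

By symmetry, it suffices to consider $B_k$ for odd $k$. At a point of $B_k$ where $apb\ne0$, (F2) gives $|s_k|\le12w_{k+1}<w_k/8$. Lemma 5(b) then gives $|p|\le2w_k$ and $b\ge\frac34w_k$. By (17), the first inequality excludes all terms of index less than $k$, and the second excludes all terms of index greater than $k$.

So only the term of index $k$ contributes on $B_k$. The first equation of (2) becomes $a_y=0$, which holds by (F2). By (14), the other two equations are exactly (8), which $(p_k,c_k)$ solves.

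The same argument applies to $\bar z^{k_1}$. Choosing $k_0$ large and applying the diffeomorphism $z\mapsto u$ completes the proof. ∎

## 7. Proof of Theorem 2

We now switch the amplifiers on by a separate wave. Add four unknowns $\gamma=(\gamma_0,\gamma_1,\gamma_2,\gamma_3)$ and put
$$\Gamma(\gamma)=\tfrac12(\gamma_3^2-\gamma_1^2)+\gamma_0(\gamma_1+\gamma_2+\gamma_3)+\tfrac16\gamma_0^3 .$$
Define
$$\Theta^{\rm odd}(r,\gamma_0)=\sum_{k\text{ odd}}\kappa_k\,\psi(\gamma_0/w_k^2)\,(r/w_{k+1})^{d_k},$$
and define $\Theta^{\rm even}$ by the same sum over even $k$. For $|r|\le1$, the term of index $k$ has $C^m$ norm at most $C_mw_{k+1}^{\,j-2-2m}$. So both functions are smooth and vanish to infinite order at $\gamma_0=0$.

Set
$$K=\tfrac12W\cdot\big(A(\Theta^{\rm odd}(a,\gamma_0))-A(0)\big)W,\qquad W=(p,b).$$
Define $L$ in the same way, using $\Theta^{\rm even}(b,\gamma_0)$ and $W=(p,a)$. These functions are separated. For each fixed $\gamma_0$, one of them vanishes identically. With $S,Y$ as in Section 2, our system is given by
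$$u=\big(S+Y,\ \gamma+\nabla_\gamma(L+K)\big),\qquad f=\big(S-Y,\ \nabla\Gamma+\nabla_\gamma(L-K)\big). \tag{18}$$
At the origin it agrees to infinite order with the uncoupled system, which consists of the free system and
$$\gamma_t+(\nabla\Gamma(\gamma))_x=0. \tag{19}$$
In particular, $(z,\gamma)\mapsto u$ is a diffeomorphism near the origin.

**Entropy.** The identities (3) become
$$dE_S=\zeta\cdot dS-L_{\gamma_0}d\gamma_0,\qquad dE_Y=\zeta\cdot dY-K_{\gamma_0}d\gamma_0.$$
Put
$$\eta=E_S+E_Y+\tfrac12|\gamma|^2+\gamma_0(L+K)_{\gamma_0},\qquad q=E_S-E_Y+\gamma\cdot\nabla\Gamma-\Gamma+\gamma_0(L-K)_{\gamma_0}.$$
Then $d\eta=(\zeta,\gamma)\cdot du$ and $dq=(\zeta,\gamma)\cdot df$. So $(\eta,q)$ is an entropy pair, and $\eta$ is uniformly convex near the origin.

**Genuinely nonlinear fields.** The eigenvalues of $D^2\Gamma(0)$ are the roots $\pm\sqrt{2\pm\sqrt3}$ of $\lambda^4-4\lambda^2+1$, with eigenvectors
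$$e=\Big(1,\ \frac1{\lambda+1},\ \frac1\lambda,\ \frac1{\lambda-1}\Big).$$
Together with $-1,0,1$, these are seven distinct speeds, so (18) is strictly hyperbolic near the origin. At the origin, $\nabla\lambda\cdot e=D^3\Gamma(e,e,e)/|e|^2=|e|^{-2}\neq0$. These four fields are therefore genuinely nonlinear nearby.

**Linearly degenerate fields.** We show that each $\lambda\in\{-1,0,1\}$ is an eigenvalue at every state. Take the Jacobian of $f-\lambda u$ with respect to $(z,\gamma)$, and delete the row and column of $\gamma_0$. What remains is block diagonal.

The block of $(\gamma_1,\gamma_2,\gamma_3)$ is $\operatorname{diag}(-1,0,1)-\lambda I$, which is singular. For the $z$-block, assume by symmetry that $L\equiv0$ at the given $\gamma_0$. Then $S=(0,W)$ and $Y=(a,A(\Theta^{\rm odd})W)$. The $z$-block is block triangular, with diagonal blocks
$$-(1+\lambda)\qquad\text{and}\qquad(1-\lambda)I-(1+\lambda)A(\Theta^{\rm odd}).$$
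It is singular because $A$ has eigenvalues $0$ and $1$.

The reduced matrix thus has a kernel of dimension at least two. Some nonzero vector in this kernel is also annihilated by the deleted row, so $\lambda$ is an eigenvalue of $Df$. These three speeds are constant, and their fields are linearly degenerate.

**The gate waves.** Let $h\mapsto\mathcal G(h)$ be the integral curve through $0$ of the fastest field of (19), parametrized by $h=\gamma_0$. Let $\lambda(h)$ be the corresponding speed, so that $\lambda(0)=\lambda_*$. Let $x=x_k+\lambda_*t$ be the centre line of the $k$-th gate strip, and solve
$$\partial_th_k+\lambda(h_k)\partial_xh_k=0,\qquad h_k(0,x)=w_k^2\,\chi\Big(\frac{x-x_k}{1000w_k}\Big).$$
The initial slope is $O(w_k)$. So if $k\ge k_0$ and $k_0$ is large in terms of $T$, then $h_k$ is smooth on $[0,T]\times\mathbb R$, with $C^1$ norm $O(w_k)$. Its characteristics deviate from lines of speed $\lambda_*$ by at most $CTw_k^2\le w_k$. Hence $h_k$ is supported in the gate strip, and it equals $w_k^2$ within distance $100w_k$ of $O_k$.

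The gate strips are disjoint, so $\gamma^{k_1}=\sum_{k=k_0}^{k_1}\mathcal G(h_k)$ solves (19). This series converges in $C^1$.

**Verification.** We claim that $(z^{k_1},\gamma^{k_1})$ solves (18). The first derivatives of $K$ and $L$ vanish where $\gamma_0=0$. They also vanish where at most one of $a,p,b$ is nonzero. By (F1), the equations hold outside the discs.

Consider $B_k$ with $k$ odd. Here $\gamma_0=h_k$. By (F2) and Lemma 4, wherever two of $a,p,b$ are nonzero we have $|s_k|,|y_k|\le5w_k$, and hence $\gamma_0=w_k^2$. Consequently, throughout $B_k$,
$$\nabla L=0,\qquad K_{\gamma_0}=0,\qquad\nabla_WK=\big(A(g(s_k))-A(0)\big)W,$$
where $g=\kappa_k(\sigma_{k+1}/w_{k+1})^{d_k}$. The system reduces to $a_y=0$, (4) and (19), all of which hold. Even $k$ is symmetric.

The same argument applies to $(\bar z^{k_1},\gamma^{k_1})$. For large $k_0$, all values lie in the required neighbourhood of the origin. Letting $k_1\to\infty$ as in Section 5 proves Theorem 2. ∎

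## 8. Proof of Proposition 3

Let $u,\bar u$ be the two solutions, with common datum $u_0$. It suffices to prove equality on a short time interval whose length depends only on $f$, the compact set and the Hölder norms. By uniform continuity we may work locally and assume that both solutions take values in one small rectangle of Riemann coordinates $(v_1,v_2)$. On this rectangle, $\nabla v_i\,Df=\lambda_i\nabla v_i$ and $\sup\lambda_1<\inf\lambda_2$.

Let $u^\epsilon$ be the mollification of $u$ in $x$. The commutator estimate of [10], which here is Taylor's formula for $f$ at $u^\epsilon$, gives
$$u^\epsilon_t+f(u^\epsilon)_x=O(\epsilon^{2\alpha-1})$$
uniformly. Thus the continuous form $\eta(u)\,dx-q(u)\,dt$ is closed for every smooth entropy pair.

Along any curve with $\dot x=\lambda_i(u)$,
$$\frac d{dt}v_i(u^\epsilon)=\big(\lambda_i(u)-\lambda_i(u^\epsilon)\big)\partial_xv_i(u^\epsilon)+O(\epsilon^{2\alpha-1})=O(\epsilon^{2\alpha-1}).$$
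So $v_i(u)$ is constant along every $i$-characteristic. The same facts hold for $\bar u$.

Fix a point $(t,x)$ with $t>0$ small. By Peano's theorem, there are backward $1$- and $2$-characteristics of $u$ from this point. Call their feet $\xi_1>\xi_2$. From $\xi_i$, draw a forward $i$-characteristic of $\bar u$. These two curves meet at a point $(\bar t,\bar x)$ with $\bar t\le Ct$. The states $u(t,x)$ and $\bar u(\bar t,\bar x)$ have the same Riemann coordinates $v_i^*=v_i(u_0(\xi_i))$. It remains to show that the two points coincide.

In terms of $H_i=q-\lambda_i\eta$, the entropy equations read
$$\partial_{v_i}H_i=-(\partial_{v_i}\lambda_i)\,\frac{H_1-H_2}{\lambda_2-\lambda_1},\qquad i=1,2 .$$
Prescribe $H_1=0$ on $\{v_1=v_1^*\}$ and $H_2=\varphi$ on $\{v_2=v_2^*\}$, with $\varphi$ smooth. This linear Goursat problem has a smooth solution on the rectangle, by Picard iteration.

Along an $i$-characteristic, $\eta\,dx-q\,dt=-H_i\,dt$. Integrating around the characteristic triangle of either solution gives
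$$\int_{\text{2-characteristic}}\varphi\,dt=-\int_{\xi_2}^{\xi_1}\eta(u_0)\,dx .$$
The right side is the same for both solutions. Taking $\varphi=1$ gives $t=\bar t$, and taking $\varphi=\lambda_2$ gives $x=\bar x$. Hence $u(t,x)=\bar u(t,x)$. ∎
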